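\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,esint,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Co}[Th]{Corollary}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Dfi}[Th]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\ls}{\lesssim}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}
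\title[Regularity for curvature energies of critical growth]{Regularity of critical immersions for curvature energies of critical growth in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study weak immersions of an $n$-manifold into a Riemannian manifold, in the borderline class $W^{h+1,n/h}$, which are critical for an energy depending on the second fundamental form and its first $h-1$ covariant derivatives. For $n=2h$ we prove smoothness, and analyticity for analytic data, whenever the Lagrangian is a polynomial of weight at most $n$ with elliptic principal part. Its coefficients may depend arbitrarily on the point and on the tangent plane. This removes all the symmetry assumptions from a recent theorem of Lan. For every $n\ge2$, odd or even, and every $h<n$, we prove $C^{1,\alpha}$ regularity and higher integrability for coercive, possibly non-polynomial Lagrangians which are rotation invariant to leading order. Counterexamples show that the relation between $n$ and the Sobolev exponents is sharp, and that the two structural hypotheses cannot both be dropped.
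\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Analytical and variational setting}
The Euler--Lagrange equation of a scale-invariant curvature energy contains terms that are merely integrable, so linear elliptic theory alone gives no gain of regularity. For the Willmore energy, Rivi\`ere~\cite{Riv08} overcame this difficulty by means of conservation laws, which Bernard~\cite{Ber} identified with the Noether currents of translations, rotations and dilations. Mondino--Rivi\`ere~\cite{MoR} treated Willmore surfaces in Riemannian manifolds. For surface energies of superquadratic growth, see~\cite{KLL,BR}.

In higher dimensions, Martino--Rivi\`ere~\cite{MR} developed a theory of weak immersions with second fundamental form in $W^{n/2-1,2}$. Regularity of critical points was proved by Bernard--Lan--Martino--Rivi\`ere~\cite{BLMR} for $n=4$, and by Lan~\cite{Lan} for all even $n=2h$. Lan's theorem is, to our knowledge, the most general one available. It gives analyticity for immersions into $\R^m$, when the Lagrangian is $|\nabla^{h-1}\II|^2$ plus a constant linear combination of complete contractions of weight $n$. Its proof combines the three conservation laws with identities specific to this principal term.

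We show that much less structure is needed. Throughout, $\Sigma$ is an oriented smooth $n$-manifold without boundary, $(N,\bar g)$ is a smooth Riemannian manifold of dimension $m>n$, and
\[
n\ge2,\qquad 1\le h\le n-1,\qquad p=n/h .
\]
The following is the local version of the class used in~\cite{MR,BLMR,Lan}.

\begin{Dfi}
A \emph{weak immersion} $\Phi\in\mathcal I_{h-1,p}(\Sigma,N)$ is a locally Lipschitz map, of class $W^{h+1,p}_{\loc}$ in charts, such that $g=\Phi^*\bar g$ is locally uniformly positive definite.
\end{Dfi}

We write $\xi_j=(\nabla^\perp)^{j-1}\II$ and give $\xi_j$ the \emph{weight} $j$. A \emph{Lagrangian} is a $C^1$ function $f(y,P,\xi_1,\dots,\xi_h)$, where $y\in N$, $P$ is an oriented $n$-plane in $T_yN$, and $\xi_j\in(P^*)^{\otimes(j+1)}\otimes P^\perp$. Its energy is
\[
E_f(\Phi)=\int_\Sigma f\big(\Phi,\,d\Phi(T\Sigma),\,\xi_1,\dots,\xi_h\big)\,d\mathrm{vol}_g .
\]
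Put $\langle\xi\rangle=1+\sum_j|\xi_j|^{1/j}$. We consider three conditions, with constants locally uniform in $(y,P)$.
\begin{enumerate}[leftmargin=2.6em,itemsep=.5ex]
\item[(G)] \emph{Critical growth.} In local trivializations, $|f|+|\p_yf|+|\p_Pf|\le C\langle\xi\rangle^n$ and $|\p_{\xi_j}f|\le C\langle\xi\rangle^{n-j}$.
\item[(C)] \emph{Coercivity.} There is a continuous $f_*(y,P,\xi_h)$, positively $p$-homogeneous in $\xi_h$, such that
\[
\p_{\xi_h}f\cdot\xi_h\ge f_*-C\Big(1+\sum_{j<h}|\xi_j|^{n/j}\Big),\qquad \int_Pf_*(y,P,D^{h+1}u)\ge c\int_P|D^{h+1}u|^p
\]
for all $u\in C_c^\infty(P,P^\perp)$, where $c>0$.
\item[(R)] \emph{Rotation invariance to leading order.} For all $\Omega\in\mathfrak{so}(T_yN)$,
\[
\Big|\frac d{dt}f\big(y,e^{t\Omega}P,e^{t\Omega}\xi\big)\Big|_{t=0}\Big|\le C|\Omega|\,\langle\xi\rangle^{n-1}.
\]
\end{enumerate}
When $n=2h$, we call $f$ an \emph{elliptic polynomial} if it is a polynomial of weight at most $n$ in $\xi$, with coefficients smooth in $(y,P)$, whose part $Q_{y,P}$ quadratic in $\xi_h$ satisfies
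\[
Q_{y,P}\big(\vt^{\otimes(h+1)}\otimes\nu\big)>0\qquad\text{for all }\ \vt\in P^*\setminus\{0\},\ \nu\in P^\perp\setminus\{0\}.
\]
By Plancherel's theorem and Young's inequality, such an $f$ satisfies (G) and (C). It need not satisfy~(R).

\subsection{The main results}
A weak immersion is a \emph{weak critical point} of $E_f$ if, in local charts of $\Sigma$ and $N$, we have $\frac d{dt}E_f(\Phi+tw)|_{t=0}=0$ for all $w\in C_c^\infty$. We say that $\Phi$ is \emph{locally a graph} of a given class if, near each point, there are a bi-Lipschitz $W^{h+1,p}$ change of coordinates and a chart of $N$ in which $\Phi$ becomes $x\mapsto(x,u(x))$, with $u$ in that class.

\begin{Th}\label{th:even}
Let $n=2h$ and let $f$ be an elliptic polynomial. Then every weak critical point $\Phi\in\mathcal I_{h-1,2}(\Sigma,N)$ of $E_f$ is locally a $C^\infty$ graph, and is smooth in any bi-Lipschitz harmonic coordinates. If $(N,\bar g)$ and $f$ are real-analytic, the same holds with ``real-analytic'' in place of ``smooth''.
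\end{Th}

The main theorem of~\cite{Lan} is the case where $N=\R^m$, $Q=|\xi_h|^2$, and $f$ is invariant under isometries and dilations. The next result covers odd dimensions and non-polynomial Lagrangians.

\begin{Th}\label{th:all}
Let $n\ge2$ and $1\le h\le n-1$, and let $f$ satisfy \textup{(G)}, \textup{(C)} and \textup{(R)}. Then every weak critical point $\Phi\in\mathcal I_{h-1,p}(\Sigma,N)$ of $E_f$ is locally a graph of class $W^{h+1,q}$ for some $q>p$. In particular, it is locally a $C^{1,\alpha}$ graph.
\end{Th}

\begin{Co}\label{co:H}
Let $H$ be the mean curvature vector.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.5em]
\item For $n\ge3$, weak critical points of $\int|H|^n$ in $\mathcal I_{0,n}(\Sigma,N)$ are locally $C^{2,1/(n-1)}$ graphs.
\item For $n\ge2$, weak critical points of $\int(1+|H|^2)^{n/2}$ in $\mathcal I_{0,n}(\Sigma,N)$ are locally smooth graphs, analytic if $(N,\bar g)$ is analytic.
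\item For $n=2h$, weak critical points of $\sum_{j=1}^h\int|\xi_j|^{n/j}$ in $\mathcal I_{h-1,2}(\Sigma,N)$ are locally $C^{h+1,\alpha}$ graphs for every $\alpha<1$.
\end{enumerate}
\end{Co}

The dimension cannot be raised in either theorem, and (G) and (C) alone are not enough.

\begin{Prop}\label{pr:ex}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.5em]
\item Let $n\ge3$, $h\ge1$, $q>1$ and $hq<n$. Then $\int|(\nabla^\perp)^{h-1}H|^q$ has a weak critical point in $\mathcal I_{h-1,q}(\R^n,\R^m)$, $m=\frac{n(n+1)}2-1$, with discontinuous tangent plane.
\item For $n=2$, $h=1$ and $N=\R^4$, there is a smooth translation invariant Lagrangian satisfying \textup{(G)} and \textup{(C)} which has a weak critical point with discontinuous tangent plane.
\end{enumerate}
\end{Prop}

\subsection{Geometric background}
Theorem~\ref{th:even} applies to the four-dimensional energy of Graham--Reichert and Zhang~\cite{GR,Zhang} in any ambient manifold. It also allows area terms, spontaneous curvature, and contractions that depend on orientations. In dimension two it includes the anisotropic Willmore energies $\int H_\gamma^2$ studied by Clarenz~\cite{Cla}, where $H_\gamma$ is the mean curvature associated with an elliptic surface tension $\gamma$. These have no rotational conservation law in general.

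Theorem~\ref{th:all} applies in every dimension to $\int|\II|^n$, to the conformally invariant energy $\int|\mathring\II|^n$, and to Chen's total mean curvature $\int|H|^n$~\cite{Chen}. In the last two cases, (C) is the Calder\'on--Zygmund inequality. The energy in Corollary~\ref{co:H}(iii) is the coercive energy of~\cite{MR}, which is not polynomial for $n\ge6$.

Two questions are not settled here. We do not prove $C^2$ regularity for general Lagrangians as in Theorem~\ref{th:all}, such as $|\II|^n$. We also do not treat scale-invariant Lagrangians that are neither polynomial nor rotation invariant.

\subsection{Strategy of the proof}
Up to a harmless term, the Euler--Lagrange equation reads
\[
\sum_{k=0}^h\int M_k\cdot D^{k+1}w=0,\qquad M_k\in L^{n/(n-k)} .
\]
The only obstruction to a decay estimate is that $M_0\in L^1$ does not act on $W^{h,p}$. We prove that an $L^1$ function does act on $W^{h,p}$ if its integral over each ball, which we call its \emph{flux}, is bounded by a suitable power of the energy near the boundary of that ball (Lemma~\ref{lm:flux}). This is in the spirit of the Brezis--Coron proof of Wente's inequality~\cite{BC}, of the Bourgain--Brezis inequalities~\cite{BB,VS}, and of Stolyarov's principle that such inequalities hold when Dirac masses are excluded~\cite{Sto}.

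Under (R), the flux bound follows by testing with infinitesimal rotations. This is the analogue of the conservation law for harmonic and $n$-harmonic maps into spheres~\cite{Hel,Str}.

For a polynomial, the part of weight $n$ with frozen base point is automatically dilation invariant. This gives a Pohozaev identity, which plays the role of stationarity in Schoen's theorem on harmonic maps from surfaces~\cite{Sch}. On an annulus, the immersion is close to a dipole whose strength is the flux, and the Pohozaev quantity of a dipole is positive definite. The main difficulty is that the approximation fails in energy norm, on a set of small capacity. We show that this set contributes a negligible amount, by a quantitative concentration-cancellation argument (compare~\cite{DM}) based on an inequality of Bourgain--Brezis and Maz'ya.

Section~\ref{sec:prel} fixes the setting and Section~\ref{sec:lin} contains the linear estimates. The flux bounds are proved in Section~\ref{sec:flux}, the theorems in Section~\ref{sec:main}, and Proposition~\ref{pr:ex} in Section~\ref{sec:ex}. No result of~\cite{MR,BLMR,Lan} is used.

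\section{Preliminaries}\label{sec:prel}
\subsection{Notation and product inequalities}
We write $B_r=B_r(0)\subset\R^n$, $H^k=W^{k,2}$, $\|\cdot\|_q=\|\cdot\|_{L^q}$, and $[D^k,a]v=D^k(av)-aD^kv$. A dot denotes Euclidean contraction, and $\mathcal M$ is the maximal operator. We fix a radial $\eta\in C_c^\infty(B_2)$ with $0\le\eta\le1$, $\eta=1$ on $B_1$ and $\eta^p$ smooth, and put $\eta_{z,r}=\eta((\cdot-z)/r)$. The norm
\[
\|v\|_{X(U)}=\sum_{j=1}^h\|D^{j-1}v\|_{L^{n/j}(U)}
\]
is invariant under $v\mapsto rv(r\,\cdot)$. For compactly supported $v$, it is equivalent to $\|D^{h-1}v\|_p$. The Leibniz rule and H\"older's inequality give
\begin{equation}\label{prod}
\|av\|_X\ls(\|a\|_\infty+\|Da\|_X)\|v\|_X,\qquad \|[D^{j-1},a]v\|_{n/j}\ls\|Da\|_X\|v\|_X\quad(j\le h).
\end{equation}
Likewise, $\|D(\psi(a))\|_X\ls\|Da\|_X$ if $\psi$ has bounded derivatives and $\|Da\|_X\ls1$. If $y$ is bi-Lipschitz and $\|D^2y\|_X\ls1$, then $\|D(a\circ y^{-1})\|_{X(y(U))}$ is comparable to $\|Da\|_{X(U)}$.

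Let $U$ be a ball, or an annulus of fixed shape, of radius $r$. If $v$ and $Dv$ have mean zero on $U$, the Sobolev--Poincar\'e inequality gives
\begin{equation}\label{poin}
r^{-1}\|v\|_{L^\infty(U)}+r^{-n/q}\|Dv\|_{L^q(U)}\le C_q\|D^2v\|_{L^n(U)},\qquad q<\infty .
\end{equation}

\begin{Lm}\label{lm:inv}
Let $y\in W^{2,n}(B_1,\R^n)$ satisfy $|Dy|+|(Dy)^{-1}|\le\Lambda$ a.e. If $\|D^2y\|_n$ is small in terms of $\Lambda$, then $y$ is bi-Lipschitz on $B_{1/2}$ and $y(B_{1/2})\supset B_c(y(0))$, with constants depending only on $n,\Lambda$. Moreover, $\det Dy$ has constant sign.
\end{Lm}
\begin{proof}
Apply~\eqref{poin} on the ball with diameter $[x,x']$, where $x,x'\in B_{1/2}$. The mean of $Dy$ on this ball is within $C\|D^2y\|_n$ of the essential range of $Dy$. Hence $|y(x)-y(x')|\ge|x-x'|/(2\Lambda)$, and invariance of domain gives the inclusion. Finally, $\det Dy\in W^{1,n}$ stays away from zero.
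\end{proof}

\subsection{Rescaling and the Euler--Lagrange equation}
Assume (G). We fix a chart of $N$, a compact subset of it, and a compact set $\cK$ of injective $m\times n$ matrices. Implicit constants may depend on these and on $n,h,f,\bar g$.

A \emph{normalized solution at scale $s$} is a map $\Phi\colon B_1\to\R^m$, with $\Phi(0)=0$ and $A:=D\Phi\in\cK$ a.e., such that $\mathbf y:=y_0+s\Phi$ is a weak critical point with values in the fixed compact set. Every weak critical point gives such maps, after restriction to balls of radius $s$ and rescaling.

We regard $\Phi$ as an immersion for the metric $\bar g(y_0+s\,\cdot)$, and now let $g$ and $\xi_j$ denote the coordinate expressions of its metric and curvature tensors. Let $\pi=\pi(\mathbf y,A)$ be the normal projection. Throughout, $\ep$ and $\delta$ are any numbers such that
\begin{equation}\label{epdel}
s^{1/n}+\|D\pi\|_{X(B_1)}\le\ep\le\delta,\qquad \|DA\|_{X(B_1)}\le\delta,
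\end{equation}
and $\delta$ is assumed small. We set
\[
\rho=s+\sum_{j=1}^h|D^jA|^{1/j},\qquad \tau=s+\sum_{j=1}^h|\xi_j|^{1/j},\qquad \mathsf B_{jk}=\pi\,\p_j\p_k\Phi=-(\p_j\pi)\,\p_k\Phi .
\]

A \emph{polynomial of weight $j$} means a weighted homogeneous polynomial in $s,DA,D^2A,\dots$, of weights $1,1,2,\dots$, with coefficients smooth in $(\mathbf y,A)$. Then $\xi_j-\pi D^jA$ is a polynomial of weight $j$ not involving $D^jA$. In particular $\tau\ls\rho$.

The rescaled energy density is $F=\hat f(\mathbf y,A,\xi_1,\dots,\xi_h)$, where
\[
\hat f(\mathbf y,A,\xi)=s^n\sqrt{\det g}\;f\big(\mathbf y,\operatorname{Im}A,s^{-1}\pi\xi_1,\dots,s^{-h}\pi\xi_h\big)
\]
and $A$ identifies $\R^n$ with $\operatorname{Im}A$. We define $\hat f_*$ from $f_*$ in the same way; it does not depend on $s$. Put $M_k=\p F/\p(D^{k+1}\Phi)$ for $-1\le k<h$, and $M_h=\p_{\xi_h}\hat f$. By (G) and the chain rule,
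\begin{equation}\label{Mk}
|M_k|\ls\tau^{n-h}\rho^{h-k}\quad(0\le k\le h),\qquad |M_{-1}|\ls s\rho^n,\qquad M_h\cdot\Xi=M_h\cdot\pi\Xi\ \text{ for all }\Xi .
\end{equation}
Dominated convergence gives the Euler--Lagrange equation
\begin{equation}\label{EL}
\sum_{k=-1}^h\int M_k\cdot D^{k+1}w=0 .
\end{equation}
By mollification, it holds for all compactly supported $w\in W^{1,\infty}\cap W^{h+1,p}$. Hence criticality does not depend on the chart of $N$, and it is preserved by orientation-preserving bi-Lipschitz $W^{h+1,p}$ reparametrizations.

\begin{Lm}\label{lm:basic}
On $B_1$ we have $\|\mathsf B\|_X\ls\ep$, $\|\xi_j-D^{j-1}\mathsf B\|_{n/j}\ls\delta\ep$, $\int\tau^n\ls\ep^p$ and $\int\rho^n\ls\delta^p$. Moreover, $\|D\pi\|_{X(U)}\ls\|\mathsf B\|_{X(U)}+s$ for open $U\subset B_1$.
\end{Lm}
\begin{proof}
The first bound follows from~\eqref{prod}. We have $\xi_1=\mathsf B+s\,c_0$ and $\xi_{j+1}=D\xi_j+c_1\xi_j$, where $c_l$ denotes a polynomial of weight $l$. Hence $\xi_j=D^{j-1}\xi_1+\sum_{i<j}c_{j-i}D^{i-1}\xi_1$. Since $\|c_l\|_{n/l}\ls\delta$ for $l\ge1$ and $s\le\ep^2$, the second bound follows. The next two follow from $n/j\ge p$. Finally, $\pi$ depends on $A$ only through $\operatorname{Im}A$. So $D\pi$ is linear in $\mathsf B$ and $s$, with coefficients smooth in $(\mathbf y,A)$.
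\end{proof}

\section{Estimates in critical Sobolev spaces}\label{sec:lin}
\subsection{A flux criterion}
Fix $\beta=1/10$ and $r_0=2^{-8}$. For a measure $\mu$, put
\[
\sigma(z,r)=r^\beta+\int\min\Big(\frac{|y-z|}r,\frac r{|y-z|}\Big)^\beta d\mu(y).
\]
The point of the following lemma is that mass concentrated near $z$ contributes little to $\sigma(z,r)$.

\begin{Lm}\label{lm:flux}
Let $1/p'<\gamma\le1$, let $\mu$ be a measure on $B_1$ of mass at most $1$, and let $T\in L^1(B_1)$ satisfy $|T|\,dx\le\mu$. Suppose that
\[
\Big|\int\eta_{z,r}T\Big|\le\sigma(z,r)^\gamma\qquad\text{for all }z\in B_{3/4},\ 0<r\le r_0 .
\]
Then $|\int T\varphi|\le C(n,h,\gamma)\|D^h\varphi\|_p$ for all $\varphi\in C_c^\infty(B_{1/2})$.
\end{Lm}
\begin{proof}
Adding to $\mu$ a unit mass at a point of $\p B_2$, we may omit the term $r^\beta$ from $\sigma$. Choose $q>p$ with $t:=\gamma q'>1$. Take a radial $\psi=\Delta^h\psi_0$, with $\psi_0\in C_c^\infty(B_1)$, normalized so that Calder\'on's formula $\varphi=\int_0^\infty\psi_r*\psi_r*\varphi\,\frac{dr}r$ holds. Here $\psi_r=r^{-n}\psi(\cdot/r)$. The range $r>r_0$ contributes at most $C\|\varphi\|_1$ to $\int T\varphi$. The rest is at most
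\[
\int_0^{r_0}\!\!\int_{B_{5/8}}I(x,r)\,|\psi_r*\varphi(x)|\,d\nu,\qquad I(x,r)=r^n|\psi_r*T(x)|,\qquad d\nu=\frac{dx\,dr}{r^{n+1}} .
\]
Since $hp=n$, we have $|\psi_r*\varphi|\ls\min\big(r^h\mathcal M(D^h\varphi),\|D^h\varphi\|_p\big)$. Integrating first in $r$ gives
\[
\int|\psi_r*\varphi|^q\,d\nu\ls\|D^h\varphi\|_p^{q-p}\int\mathcal M(D^h\varphi)^p\,dx\ls\|D^h\varphi\|_p^q .
\]
It therefore suffices to prove $\int I^{q'}d\nu\ls1$.

Fix $(x,r)$ and $z\in B_r(x)$. The function $\psi((x-\cdot)/r)-\psi((x-z)/r)\eta_{z,r}$ is supported in $B_{2r}(z)$, is $C/r$-Lipschitz, and vanishes at $z$. The hypothesis thus gives $I\ls\sigma^\gamma$, where $\sigma=\sigma(z,r)$. Set
\[
b(y)=\Big(1-\frac{|y-x|}r\Big)_+,\qquad m_0=\int b\,d\mu,\qquad \mathsf m=\mathsf m(z,r)=\int\frac{d\mu(y)}{1+(|y-z|/r)^\beta}.
\]
Then $I\ls m_0$ and $\sigma\ls\mathsf m\le2$, and $r\,\p_r\mathsf m$ is comparable to $\sigma$. From $b(z)\le b(y)+|y-z|/r$ we get $b(z)\,\mathsf m\ls m_0+\sigma$. If $m_0>0$, it follows that
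\[
\frac{b(z)}{m_0}\,I^{q'}\ls\frac{m_0+\sigma}{m_0\,\mathsf m}\min(m_0,\sigma)^t\ls\sigma\,\mathsf m^{t-2}.
\]
Integrating against $d\mu(z)$ gives $I(x,r)^{q'}\ls\int_{B_r(x)}\sigma\,\mathsf m^{t-2}\,d\mu(z)$. This also holds if $m_0=0$. By Fubini's theorem,
\[
\int I^{q'}d\nu\ls\int\!\!\int_0^{r_0}\mathsf m^{t-2}\,\p_r\mathsf m\;dr\,d\mu(z)\ls\frac1{t-1}.\qedhere
\]
\end{proof}

\subsection{Bounded primitives and capacity in \texorpdfstring{$H^{n/2}$}{H(n/2)}}
In this subsection $n=2h$. We write $\|e\|_*=\|e\|_\infty+\|De\|_X$. The next lemma is a version of inequalities of Bourgain--Brezis~\cite{BB} and Maz'ya~\cite{Maz}. We include a proof, which follows the Fourier approach of~\cite{Maz,Mir}.

\begin{Lm}\label{lm:BB}
For every $1$-form $\alpha\in H^h(\R^n)$ there is a $1$-form $e$ on $\R^n$ with $de=d\alpha$ and $\|e\|_*\ls\|D^{h-1}d\alpha\|_2$.
\end{Lm}
\begin{proof}
Let $V=\dv S$, with $S\in C_c^\infty$ skew-symmetric. Suppose $V=V_1+V_2$, where $V_1\in L^1$ and $V_2=(D^h)^*V'$ with $V'\in L^2$. Let $\|\cdot\|$ be the norm of $\dot H^{-h}$, and consider the form
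\[
b(U,U')=\int|\vt|^{-n}\Big(I-n\frac{\vt\otimes\vt}{|\vt|^2}\Big)\hat U\cdot\overline{\hat U'}\,d\vt ,
\]
which is bounded on $\dot H^{-h}$. Its kernel is homogeneous of degree $-n$ with mean zero on spheres. So the truncations of this kernel have uniformly bounded Fourier transforms~\cite[Ch.~II]{Ste}, and $|b(V_1,V_1)|\ls\|V_1\|_1^2$. Since $\dv V=0$,
\[
\|V\|^2=b(V,V)=b(V_1,V_1)+2b(V,V_2)-b(V_2,V_2).
\]
Hence $\|V\|\ls\|V_1\|_1+\|V'\|_2$. By Plancherel's theorem and $\dv V=0$,
\[
\Big|\int\alpha\cdot V\Big|\ls\|D^{h-1}d\alpha\|_2\,(\|V_1\|_1+\|V'\|_2).
\]
The Hahn--Banach theorem gives $(e,e')\in L^\infty\times L^2$, of norm $\ls\|D^{h-1}d\alpha\|_2$, such that $\int\alpha\cdot V=\int e\cdot V_1+\int e'\cdot V'$ for all these decompositions. Taking $S=0$ gives $e'=D^he$, and taking $V'=0$ gives $de=d\alpha$. The Gagliardo--Nirenberg inequality bounds the intermediate derivatives.
\end{proof}

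Let $G_k$ be the Bessel kernel of order $k$, and let $\operatorname{Cap}$ be the capacity associated with $H^h=G_h*L^2$. We use two facts from~\cite[Ch.~2]{AH}. First, if a potential $G_k*\nu$ of a positive measure is at most $1$ on $\supp\nu$, then it is at most $C(n)$ everywhere. Second, each compact set $K$ carries a measure $\nu_K$ of mass $\operatorname{Cap}K$ with $G_{2h}*\nu_K\le1$ on $\supp\nu_K$.

\begin{Lm}\label{lm:cap}
Let $\nu\ge0$ satisfy $\|\nu\|_{L^1(\R^n)}\le1$, and let $t>0$. There is $W\in H^h(\R^n)$ with
\[
\|W\|_{H^h}\ls t^{-1},\qquad \|G_h*\nu\|_{L^2(\{|W|<1\})}\ls t .
\]
\end{Lm}
\begin{proof}
The set $S=\{G_{2h}*\nu\le t^2\}$ is closed. The potential $G_h*(\mathbf 1_S\,G_h*\nu)$ is at most $t^2$ on $S$, hence at most $Ct^2$ everywhere. Integrating it against $\nu$ gives $\int_S(G_h*\nu)^2\ls t^2$. If $K$ is compact and disjoint from $S$, then $t^2\operatorname{Cap}K\le\int(G_{2h}*\nu_K)\,\nu\ls1$. Thus the open set $\R^n\setminus S$ has capacity $\ls t^{-2}$. So there is $W$ with $W\ge1$ on this set and $\|W\|_{H^h}\ls t^{-1}$.
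\end{proof}

\section{Estimates for the Noether currents}\label{sec:flux}
Let $\Phi$ be a normalized solution. This section proves the following estimate.

\begin{Prop}\label{pr:res}
Suppose either that $f$ satisfies \textup{(G)} and \textup{(R)}, or that $f$ is an elliptic polynomial and $\ep=\delta$. Then
\[
\Big|\int M_h\cdot D^{h+1}w\Big|\ls\ep^{p-1}\delta^{\frac1{6h}}\|D^{h+1}w\|_p\qquad\text{for all }w\in W_0^{h+1,p}(B_{1/2}).
\]
\end{Prop}

For $z\in B_{3/4}$ and $0<r\le r_0$, we define the flux as the $m\times n$ matrix
\[
\Theta(z,r)=\int\eta_{z,r}M_0 .
\]

\subsection{The current associated with rotations}
\begin{Lm}\label{lm:rot}
Assume \textup{(G)} and \textup{(R)}, and let $\cA=B_{2r}(z)\setminus \overline{B_r(z)}$. Then
\[
|\Theta(z,r)|\ls\|\tau\|_{L^n(\cA)}^{n-h}\,\|\rho\|_{L^n(\cA)}+sr .
\]
\end{Lm}
\begin{proof}
Put $a=\|\tau\|_{L^n(\cA)}^{n-h}$ and $b=\|\rho\|_{L^n(\cA)}\ls1$. By~\eqref{Mk}, $\|M_k\|_{L^{n/(n-k)}(\cA)}\ls ab^{h-k}$. Subtract an affine map from $\Phi$ to obtain $v$, such that $v$ and $Dv=A-A_0$ have mean zero on $\cA$. The matrix $A_0$ is within $C\delta$ of $\cK$, hence uniformly injective. For the two test functions below, $M_{-1}$ contributes $O(sr)$ to~\eqref{EL}.

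First test with $w=\eta_{z,r}A_0S(x-z)$, where $S$ is an $n\times n$ matrix with $|S|\le1$. Apart from $\Theta\cdot A_0S$, the terms with $0\le k\le h$ are integrals over $\cA$. Those with $k<h$ are $O(ab)$. Since $\pi A_0=\pi(A_0-A)$, the term $k=h$ is at most $Car^{-h}\|A-A_0\|_{L^p(\cA)}\ls ab$, by~\eqref{Mk} and~\eqref{poin}. Hence $|\Theta\cdot A_0S|\ls ab+sr$.

Next let $\Omega$ be skew for $\bar g(\mathbf y(z))$, with $|\Omega|\le1$. We claim that
\begin{equation}\label{rot}
\Big|\sum_{k=0}^hM_k\cdot\Omega D^kA\Big|\ls s\rho^{n-1}+s|x-z|\rho^n .
\end{equation}
At the cost of the last term, we may assume that $\Omega$ is skew for $\bar g(\mathbf y(x))$. The left side is the derivative of $F$ when $e^{t\Omega}$ acts on $(A,\dots,D^hA)$ and $\mathbf y$ is fixed. This action preserves $g$ and rotates the tangent plane. It also rotates the part of $\xi_j$ that does not contain $s$, which is the expression of $\xi_j$ for a constant metric. The rest of $\xi_j$, and its $t$-derivative, are $O(s\rho^{j-1})$. So~\eqref{rot} follows from (G) and (R).

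Now test with $w=\eta_{z,r}\Omega v$. The commutator $[D^{k+1},\eta_{z,r}]v$ is supported in $\overline\cA$, and its $L^{n/k}$ norm is $O(b)$ by~\eqref{poin}. Therefore
\[
\int\eta_{z,r}\sum_{k=0}^hM_k\cdot\Omega D^kA-\Theta\cdot\Omega A_0=O(ab+sr).
\]
The integral is $O(sr)$ by~\eqref{rot}. Every matrix of norm one can be written as $A_0S+\Omega A_0$ with $S$ and $\Omega$ bounded, and the lemma follows.
\end{proof}

\subsection{The current associated with dilations}
In this subsection $n=2h$ and $f$ is an elliptic polynomial. We begin with the linear model. Let $a_0$ be a constant symmetric bilinear form on $(h+1)$-tensors with values in a Euclidean space. Assume that its symbol $a_0(\vt)$, defined by
\[
a_0(\vt)\nu\cdot\nu'=a_0(\vt^{\otimes(h+1)}\otimes\nu)\cdot(\vt^{\otimes(h+1)}\otimes\nu'),
\]
is positive definite for $|\vt|=1$. For a matrix $\Theta$, the plane wave formula~\cite{John}
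\begin{equation}\label{dip}
u_0(x)=(2\pi)^{-n}\int_{S^{n-1}}(x\cdot\vt)\log|x\cdot\vt|\;a_0(\vt)^{-1}\Theta\vt\,d\vt
\end{equation}
defines the \emph{dipole} of strength $\Theta$. Indeed, $D^2u_0$ has Fourier transform $-i\,a_0(\vt)^{-1}\Theta\vt\otimes\vt\otimes\vt$. So $u_0$ is smooth away from the origin, and
\begin{equation}\label{dipeq}
\int a_0D^{h+1}u_0\cdot D^{h+1}w=-\Theta\cdot Dw(0)\qquad(w\in C_c^\infty).
\end{equation}

\begin{Lm}\label{lm:dip}
Put $Y_0=u_0-(Du_0)x$ and $F_0=\frac12a_0D^{h+1}u_0\cdot D^{h+1}u_0$. For every constant vector $c$,
\[
\mathcal P:=\int a_0D^{h+1}u_0\cdot[D^{h+1},\eta](Y_0+c)+F_0\;x\cdot D\eta\ \gtrsim\ |\Theta|^2 .
\]
\end{Lm}
\begin{proof}
Let $S=(2\pi)^{-n}\int_{S^{n-1}}a_0(\vt)^{-1}\Theta\vt\otimes\vt\,d\vt$, so that $\Theta\cdot S\gtrsim|\Theta|^2$. By~\eqref{dip}, we have $u_0(tx)=tu_0(x)+t\log t\,Sx$ and $Y_0=-Sx$. By~\eqref{dipeq}, the first term of $\mathcal P$ equals $\Theta\cdot S$. Since $F_0$ is homogeneous of degree $-n$, the second term equals $-\int_{S^{n-1}}F_0$.

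Test~\eqref{dipeq} with $w=(\eta-\eta_{0,t})u_0+\eta_{0,t}\log t\,Sx$. On $B_{2t}$ we have $|D^{h+1}w|\ls|\Theta|t^{-h}$. As $t\to0$, this gives
\[
2|\log t|\int_{S^{n-1}}F_0+O(1)=|\log t|\,\Theta\cdot S .
\]
Hence $\mathcal P=\frac12\Theta\cdot S$.
\end{proof}

The flux is easily bounded by the first power of the norm of $DA$ on an annulus. The next lemma improves the power to $7/6$.

\begin{Lm}\label{lm:dil}
Let $J$ be the integer with $2^J\le r^{-1/2}<2^{J+1}$. Put $\cA_j=\{2^{j-1}r<|x-z|<2^{j+1}r\}$, and define $\la>0$ by
\[
\la^3=r^{1/8}+\sup_{j\le J}2^{-|j|/4}\|DA\|_{X(\cA_j)} .
\]
Then $|\Theta(z,r)|\ls\la^{7/2}$.
\end{Lm}
\begin{proof}
Since $|\Theta|\ls1$, we may assume that $\la$ is small.

\smallskip\noindent\emph{Step 1: freezing the base point.}
The density $F$ is a polynomial of weight $n$. Delete its monomials containing $s$, and replace $\mathbf y$ by $\mathbf y(z)$ in its coefficients. The result is the density of a curvature energy for a constant metric. It is invariant under reparametrizations, translations and dilations. After a linear change of ambient coordinates, the constant metric is Euclidean.

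On $B_{2^Jr}(z)$, this operation changes $M_k$ by $O(s\rho^{n-k-1}+s|x-z|\rho^{n-k})$, whose $L^{n/(n-k)}$ norm is $O(r^{1/2})$. On the same ball, the Newtonian potential expresses $M_{-1}$ as the divergence of a field of $L^1$ norm $O(r^{1/2})$. Note that $r^{1/2}\le\la^{12}$.

From now on $F$, $M_k$ and $\Theta$ refer to the frozen density, and we rescale so that $z=0$ and $r=1$. For $w$ supported in $B_{2^J}$ we then have
\begin{equation}\label{EL2}
\sum_{k=0}^h\int(M_k+E_k)\cdot D^{k+1}w=0,\qquad \|E_k\|_{L^{n/(n-k)}(B_{2^J})}\ls\la^{12},\qquad 2^{-J}\ls\la^{12}.
\end{equation}
Let $\cU=\{\frac12<|x|<4\}$ and $\cV=\{\frac14<|x|<8\}$, so that $\|DA\|_{X(\cV)}\ls\la^3$. Let $A_0$ be the mean of $A$ on $\cV$, and put $\pi_0=\pi(A_0)$. Translate $\Phi$ so that $v=\Phi-A_0x$ has mean zero on $\cV$, and put $u=\pi_0v$.

There is a symmetric form $a(A)$, smooth in $A$, such that
\[
M_h=a(A)D^hA+R,\qquad F=\tfrac12a(A)D^hA\cdot D^hA+R'.
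\]
Each monomial of $R$, and of $M_k$ for $k<h$, has at least two factors $D^jA$. Each monomial of $R'$ has at least three. The form $a_0=a(A_0)$ depends only on the $\pi_0$-components of its arguments, and its symbol is uniformly positive definite on $\operatorname{Im}\pi_0$.

Testing~\eqref{EL2} with $\eta$ times a linear map, as in Lemma~\ref{lm:rot}, gives
\begin{equation}\label{tan}
|\Theta|\ls\la^3,\qquad |\Theta-\pi_0\Theta|\ls\la^6 .
\end{equation}
Let $u_0$ be the dipole of strength $\pi_0\Theta$, with values in $\operatorname{Im}\pi_0$. Its derivatives are $O(\la^3)$ on $\cU$. By~\eqref{tan} and Lemma~\ref{lm:dip}, it suffices to prove $\mathcal P=O(\la^7)$.

\smallskip\noindent\emph{Step 2: weak approximation by the dipole.}
Put $N_k=\pi_0(M_k+E_k)$ for $k<h$, and $N_h=\pi_0(M_h+E_h)-a_0D^{h+1}u$, all extended by zero outside $B_{2^J}$. In this ball,
\[
(D^{h+1})^*a_0D^{h+1}u=-\sum_{k=0}^h(D^{k+1})^*N_k .
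\]
We have $|N_h|\ls|A-A_0||D^hA|+|R|+|E_h|$. Applying~\eqref{poin} on the annuli between $\cA_j$ and $\cV$ gives $(\fint_{\cA_j}|A-A_0|^2)^{1/2}\ls2^{|j|/4}\la^3$. With $q=\frac{2n}{n+1}$, we obtain
\begin{equation}\label{Nk}
\begin{gathered}
\|N_k\|_{L^1(\cA_j)}\ls2^{jk+|j|/2}\la^6\quad(k\le h),\qquad \|N_k\|_{L^{n/(n-k)}(\cV)}\ls\la^6\quad(k<h),\\
\|N_h\|_{L^q(\cV)}\ls\la^6,\qquad \|N_h\|_{L^2(\cV)}\ls\la^3 .
\end{gathered}
\end{equation}

For $2\le l\le h+1$, let $K_{l,k}$ be the kernel of $-D^l\big((D^{h+1})^*a_0D^{h+1}\big)^{-1}(D^{k+1})^*$. It is smooth away from the origin and homogeneous of degree $1-l-k$. It is locally integrable, except that $K_{h+1,h}$ defines a Calder\'on--Zygmund operator, possibly plus a constant matrix.

The function $D^2u-\sum_kK_{2,k}*N_k$ solves the homogeneous system in $B_{2^J}$. Its weak $L^n$ norm is bounded, because $\|N_k\|_{n/(n-k)}\ls1$. By interior estimates, it is $O(2^{-J})$ on $B_4$, together with its derivatives.

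Let $x\in\cU$ and split each convolution into three regions. By~\eqref{Nk}, the region $|y|\ge8$ contributes $O(\la^6)$, since $|K_{l,k}(x-y)|\ls|y|^{-k-1}$ there. The region $|y|\le\frac14$ contributes $O(\la^6)$ if $k\ge1$. For $k=0$, we use $|K_{l,0}(x-y)-K_{l,0}(x)|\ls|y|$ and $\int_{B_{1/4}}N_0=\pi_0\Theta+O(\la^6)$. We conclude that
\begin{equation}\label{rep}
D^l(u-u_0)=\sum_{k=0}^hK_{l,k}*(\mathbf 1_\cV N_k)+O(\la^6)\quad\text{on }\cU,\qquad 2\le l\le h+1 .
\end{equation}
By~\eqref{Nk} and the Hardy--Littlewood--Sobolev inequality, the terms with $0<k<h$ are $O(\la^6)$ in $L^2(\cU)$. Those with $k=0$ or $k=h$ are $O(\la^6)$ in $L^q(\cU)$. By the Sobolev--Poincar\'e inequality, there is an affine map $\ell$ with
\begin{equation}\label{weak}
\|u-u_0-\ell\|_{H^h(\cU)}\ls\la^6,\qquad |\ell(0)|\ls\la^3 .
\end{equation}

\smallskip\noindent\emph{Step 3: strong approximation outside a small set.}
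Apply Lemma~\ref{lm:cap} to a multiple of $\la^{-6}\mathbf 1_\cV|N_0|$, with $t=\la^{-2}$, to obtain $W$. Extend $(A-A_0)|_\cV$ to a function $\tilde A$ with $\|\tilde A\|_{H^h(\R^n)}\ls\la^3$. Set
\[
Z=(\la^{-1}\tilde A,W),\qquad \cG=\cU\cap\{|Z|\le\tfrac34\},\qquad \cS=\cU\cap\{\tfrac18\le|Z|\le\tfrac34\}.
\]
Then $\|Z\|_{H^h}\ls\la^2$, and $|A-A_0|\le\la$ on $\cV\cap\{|Z|<1\}$.

Consider~\eqref{rep} with $l=h+1$. Since $|K_{h+1,0}|\ls G_h$ on bounded sets, the term $k=0$ is $O(\la^4)$ in $L^2(\cG)$, by the choice of $W$.

For the term $k=h$, let $\chi$ be a smooth function of $Z$, equal to $1$ where $|Z|\le\frac34$ and to $0$ where $|Z|\ge1$. Then $\|\chi N_h\|_{L^2(\cV)}\ls\la^4$ and $\|\chi\|_{\rm BMO}\ls\|D\chi\|_n\ls\la^2$. By the theorem of Coifman--Rochberg--Weiss~\cite{CRW}, the commutator of $\chi$ with a Calder\'on--Zygmund operator has norm $\ls\|\chi\|_{\rm BMO}$ on $L^2$. Hence $\|\chi\,K_{h+1,h}*(\mathbf 1_\cV N_h)\|_2\ls\la^4+\la^2\la^3$.

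Thus $\|D^{h+1}(u-u_0)\|_{L^2(\cG)}\ls\la^4$. Put $Y=\Phi-Ax=v-(Dv)x$ and $c=\ell(0)$. Using also~\eqref{weak}, we get
\begin{equation}\label{good}
\begin{gathered}
\|M_h-a_0D^{h+1}u_0\|_{L^2(\cG)}+\sum_{j=0}^h\|D^j(\pi_0Y-Y_0-c)\|_{L^2(\cG)}\ls\la^4,\\
\|F-F_0\|_{L^1(\cG)}\ls\la^7,\qquad \|Y\|_{L^\infty(\cG)}\ls\la .
\end{gathered}
\end{equation}
On all of $\cU$ we have $|Y|\ls1$ and $\|Y\|_2+\|DY\|_X\ls\la^3$. Finally, $|\cS|^{1/2}\ls\|Z\|_2\ls\la^2$, so $\|M_h\|_{L^2(\cS)}\ls\la^4$.

\smallskip\noindent\emph{Step 4: the Pohozaev identity.}
Invariance under dilations and under reparametrizations gives the pointwise identities
\[
\sum_{k=0}^hM_k\cdot D^{k+1}\Phi=0,\qquad \sum_{k=0}^hM_k\cdot[D^{k+1},V^i]\,\p_i\Phi=F\dv V
\]
for any vector field $V$. Let $\psi\in W^{1,\infty}\cap H^{h+1}$ be a scalar function supported in $B_4$. Taking $V=\psi x$ and $V=x$, we find $\sum_kM_k\cdot[D^{k+1},\psi](Ax)=F\,x\cdot D\psi$. Therefore
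\begin{equation}\label{poh}
\sum_{k=0}^hM_k\cdot D^{k+1}(\psi\Phi)=\sum_{k=0}^hM_k\cdot[D^{k+1},\psi]Y+F\,x\cdot D\psi=:\sum_{l=0}^hJ_l\cdot D^{l+1}\psi .
\end{equation}
Here $J_l$ is a sum of contractions of $M_k\otimes D^{k-l}Y$ with $k\ge l$, plus $Fx$ when $l=0$. By Step 3,
\begin{equation}\label{Jl}
\|J_l\|_{L^{n/(n-l)}(\cU)}\ls\la^6\quad(l<h),\qquad \|J_h\|_{L^2(\cU)}\ls\la^3,\qquad \|J_h\|_{L^2(\cS)}\ls\la^5 .
\end{equation}
For a $1$-form $\alpha$ supported in $\cU$, put $\cJ(\alpha)=\sum_l\int J_l\cdot D^l\alpha$. If $d\psi$ is supported in $\cU$, then~\eqref{EL2} and~\eqref{poh} give
\begin{equation}\label{closed}
|\cJ(d\psi)|\ls\la^{12}\|d\psi\|_* .
\end{equation}

Let $\chi_0$ be a smooth function of $Z$, equal to $1$ where $|Z|\le\frac14$ and to $0$ where $|Z|\ge\frac12$. In $\cJ(\chi_0\,d\eta)$, the terms in which a derivative falls on $\chi_0$ are integrals over $\cS$. They are $O(\la^7)$ by~\eqref{Jl}, since $\|D\chi_0\|_X\ls\la^2$. What remains is
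\[
\int\chi_0\Big(\sum_{k=0}^hM_k\cdot[D^{k+1},\eta]Y+F\,x\cdot D\eta\Big).
\]
The terms with $k<h$ are $O(\la^6\cdot\la)$. In the others, \eqref{good} allows us to replace $M_h$, $Y$, $F$ by $a_0D^{h+1}u_0$, $Y_0+c$, $F_0$, with an error $O(\la^7)$. The factor $\chi_0$ can then be removed, because $\|1-\chi_0\|_{L^1(\cU)}\ls\la^2$. Hence
\begin{equation}\label{goodpart}
\cJ(\chi_0\,d\eta)=\mathcal P+O(\la^7).
\end{equation}

\smallskip\noindent\emph{Step 5: cancellation on the bad set.}
Let $\alpha=(1-\chi_0)\,d\eta$. Then $d\alpha=-d\chi_0\wedge d\eta$, so Lemma~\ref{lm:BB} gives $e_1$ with $de_1=d\alpha$ and $\|e_1\|_*\ls\la^2$.

Let $\chi_1$ be the product of two cutoffs. The first lies in $C_c^\infty(\cU)$ and equals $1$ on $\supp d\eta$. The second is a smooth function of $Z$, equal to $1$ where $\frac14\le|Z|\le\frac12$ and to $0$ unless $\frac18<|Z|<\frac34$. Then $\|D\chi_1\|_X\ls\la^2$ and $\chi_1\,d\alpha=d\alpha$. The form $\chi_1e_1$ and its derivatives vanish a.e.\ outside $\cS$. So~\eqref{Jl} gives
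\[
|\cJ(\chi_1e_1)|\ls\la^5\la^2 .
\]

The form $\alpha'=\alpha-\chi_1e_1$ satisfies $d\alpha'=-d\chi_1\wedge e_1$, whose $X$ norm is $O(\la^4)$ by~\eqref{prod}. A second application of Lemma~\ref{lm:BB} gives
\[
\alpha'=d\psi+e_2,\qquad \|e_2\|_*\ls\la^4 .
\]
On fixed collars of the two boundary spheres of $\cU$, we have $\alpha'=0$ and hence $d\psi=-e_2$. On each collar, use a cutoff to interpolate between $\psi$ and its mean on that collar, and extend by constants. Then subtract the outer constant. We obtain $\tilde\psi$, supported in $B_4$, such that $d\tilde\psi$ and $e_3=\alpha'-d\tilde\psi$ are supported in $\cU$. Moreover, $\|d\tilde\psi\|_*\ls1$ and $\|e_3\|_*\ls\la^4$. By~\eqref{Jl} and~\eqref{closed},
\[
|\cJ(\alpha')|\ls\la^{12}+\la^3\la^4 .
\]
Thus $\cJ(\alpha)=O(\la^7)$. Since $\cJ(d\eta)=O(\la^{12})$ by~\eqref{closed}, equation~\eqref{goodpart} yields $\mathcal P=O(\la^7)$.
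\end{proof}

\subsection{Proof of Proposition~\ref{pr:res}}
By density, we may take $w\in C_c^\infty(B_{1/2})$. By~\eqref{Mk} and Lemma~\ref{lm:basic},
\[
\|M_k\|_{n/(n-k)}\ls\ep^{p-1}\delta^{1/h}\quad(0\le k<h),\qquad \|M_{-1}\|_1\ls s\le\ep^{p-1}\delta^{1/h}.
\]
In view of~\eqref{EL} and the Sobolev inequality, only $\int M_0\cdot Dw$ remains to be estimated. Let $\mu=c\,(\ep^{-p}\tau^n+\delta^{-p}\rho^n)\,dx$ on $B_1$, with $c>0$ so small that the mass is at most $1$. By Young's inequality, $|M_0|\,dx\ls\ep^{p-1}\delta\,\mu$.

Under (R), Lemma~\ref{lm:rot} gives
\[
|\Theta(z,r)|\ls\ep^{p-1}\delta^{1/h}\sigma(z,r)^\gamma,\qquad \gamma=\frac{n-h+1}n\in\Big(\frac1{p'},1\Big],
\]
and Lemma~\ref{lm:flux} concludes the proof.

In the polynomial case, take $z=0$ for convenience of notation and put $\omega(x)=\min(|x|/r,r/|x|)^{1/2}$. For $1\le k<h$ we have $\dv(\omega|x|^{-2k}x)\ge\omega|x|^{-2k}$. Integration by parts gives the Hardy inequality
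\[
\int\omega|x|^{-2k}|v|^2\ls\int\omega|x|^{2-2k}|Dv|^2
\]
for compactly supported $v$. Apply it successively to $\eta_{0,1/8}DA$ and its derivatives, and use the Sobolev inequality on $\cA_j\subset B_{1/8}$. For $j\le J$ this gives
\[
2^{-|j|/2}\|DA\|_{X(\cA_j)}^2\ls\sum_{l=1}^h\int_{B_{1/8}}\omega|x|^{2l-2h}|D^lA|^2\ls\int_{B_{1/4}}\omega|D^hA|^2+r^{1/2}\delta^2\ls\delta^2\sigma .
\]
So Lemma~\ref{lm:dil} yields $|\Theta|\ls r^{7/48}+(\delta^2\sigma)^{7/12}$. We also have $|\Theta|\ls\delta^2$, and
\[
\min(\delta^2,r^{7/48})\le(\delta^2r^{5/48})^{7/12}\le(\delta^2\sigma)^{7/12}.
\]
Hence $|\Theta|\ls\delta^{7/6}\sigma^{7/12}$. Since $\frac7{12}>\frac12$, Lemma~\ref{lm:flux} gives $|\int M_0\cdot Dw|\ls\delta^{7/6}\|D^{h+1}w\|_2$. \qed

\section{Proof of the main theorems}\label{sec:main}
\subsection{A choice of coordinates}
In the polynomial case, Proposition~\ref{pr:res} requires coordinates in which $D^2\Phi$ is controlled by $D\pi$. As in~\cite{Hel,MR}, we obtain them from a moving frame. The frame is built by parallel transport across scales, an idea also found in Tao's caloric gauge~\cite{Tao}.

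\begin{Lm}\label{lm:gauge}
Let $n=2h$ and let $\Phi$ be a normalized solution. There is an orientation-preserving, uniformly bi-Lipschitz map $y$ on $B_{1/2}$ with $y(0)=0$, $y(B_{1/2})\supset B_c$ and $\|D^2y\|_X\ls\delta$, such that
\[
\|D^2(\Phi\circ y^{-1})\|_{X(B_c)}\ls\ep .
\]
\end{Lm}
\begin{proof}
Let $P$ now be the Euclidean projection onto $\operatorname{Im}A$. It is a smooth function of $\pi$, so $\|DP\|_X\ls\ep$. Fix $0\le\varphi\in C_c^\infty(B_1)$ with unit integral. For $x\in B_1$ and $0<t\le1$, the matrix $\int\varphi(x')P((1-t)x+tx')\,dx'$ is within $C\ep$ of the manifold of orthogonal projections of rank $n$, by Poincar\'e's inequality. Let $P_t(x)$ be the nearest such projection. Note that $P_1$ is constant.

Let $E_1$ be a constant $m\times n$ matrix whose columns are an orthonormal basis of $\operatorname{Im}P_1$, and solve $\dot E_t=\dot P_tE_t$. Then $P_tE_t=E_t$ and $E_t^TE_t=I$. With $\omega_t=E_t^TDE_t$, differentiation of these relations and of $P_t^2=P_t$ gives
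\[
DE_t=(DP_t)E_t+E_t\omega_t,\qquad \dot\omega_t=E_t^T(\dot P_t\,DP_t-DP_t\,\dot P_t)E_t,\qquad \omega_1=0 .
\]
Fix $j\le h$ and put $m_t=\min\big(t^{-1},\sum_{i=1}^j\mathcal M(\mathbf 1_{B_1}D^iP)^{1/i}\big)$. For $1\le i\le j$ we have
\[
|D^iP_t|\ls m_t^i,\qquad |D^{i-1}\dot P_t|\ls(1+m_t)\,m_t^{i-1},\qquad |\dot P_t|\ls m_t .
\]
We claim that $|D^iE_t|\ls m_t^i$ for $i\le j$. If this holds below order $i$, then $|D^{i-1}\dot\omega_t|\ls(1+m_t)m_t^i$. Since $\int_t^1(1+m_{t'})m_{t'}^i\,dt'\ls m_t^i$, it holds at order $i$.

By the maximal theorem, $\|D^jE_t\|_{n/j}\ls\sum_{i\le j}\ep^{j/i}\ls\ep$. Letting $t\to0$ along a subsequence, we obtain an orthonormal frame $E$ of $\operatorname{Im}A$ with $\|DE\|_X\ls\ep$.

Regard the rows of $\mathsf e=E^TA$ as $1$-forms. Their exterior derivatives are bilinear in $DE$ and $A$, so they are $O(\ep)$ in $H^{h-1}(B_1)$. A closed $2$-form in $H^{h-1}(B_1)$ has a primitive in $H^h(B_1)$, with a linear bound~\cite{CM}. Extend these primitives to $\R^n$ and apply Lemma~\ref{lm:BB}. We obtain
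\[
\mathsf e=Dy+e\quad\text{on }B_1,\qquad \|e\|_*\ls\ep .
\]
Thus $Dy$ and its inverse are bounded, $\|D^2y\|_X\ls\delta$, and Lemma~\ref{lm:inv} applies. Changing the sign of a column of $E$ if necessary, we have $\det Dy>0$. Finally,
\[
D(\Phi\circ y^{-1})\circ y=E\,\mathsf e\,(Dy)^{-1}=E+E\,e\,(Dy)^{-1},
\]
and the derivative of the right side is $O(\ep)$ in $X$.
\end{proof}

\subsection{Morrey decay estimates}
\begin{Prop}\label{pr:decay}
Let $f$ be as in Theorem~\ref{th:even} or Theorem~\ref{th:all}. For each $\kappa>0$ there are $\theta,\delta_0\in(0,1)$ such that every normalized solution with $\delta\le\delta_0$ satisfies $\|D\pi\|_{X(B_\theta)}\le\kappa\ep$.
\end{Prop}
\begin{proof}
In the polynomial case, replace $\Phi$ by $c^{-1}\Phi\circ y^{-1}(c\,\cdot)$, with $y$ from Lemma~\ref{lm:gauge}. This is a normalized solution at scale $cs$, for another fixed set $\cK$. It satisfies~\eqref{epdel} with both $\ep$ and $\delta$ replaced by $C\ep$. The conclusion transfers back to $\Phi$, up to fixed factors in $\kappa$ and $\theta$. So we may assume that Proposition~\ref{pr:res} applies. Below, $o(1)$ tends to zero uniformly as $\delta+\theta\to0$.

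\smallskip\noindent\emph{Step 1: the curvature is almost a derivative.}
Let $\zeta$ be supported in $\overline{B_{1/4}}$, with $|\zeta|\le1$ and $\|D\zeta\|_X=o(1)$. We claim that there is $w_\zeta\in W_0^{h+1,p}(B_{1/2})$ with
\begin{equation}\label{hess}
\|D^{h+1}w_\zeta-\zeta\xi_h\|_p+\|D^{h-1}(\zeta\mathsf B)-\zeta\xi_h\|_p=o(1)\ep .
\end{equation}
The second term is controlled by~\eqref{prod} and Lemma~\ref{lm:basic}. The tensor $S=\zeta\mathsf B$ is symmetric, and
\[
R_{ijk}:=\p_iS_{jk}-\p_jS_{ik}=\p_i\pi\,\p_j(\zeta\p_k\Phi)-\p_j\pi\,\p_i(\zeta\p_k\Phi).
\]
For $h\ge2$, H\"older's inequality gives $\|D^{h-2}R\|_p=o(1)\ep$. For $h=1$, we have $\|R\|_{\dot W^{-1,n}}=o(1)\ep$. When $n\ge3$, this follows from $L^{n/2}\subset\dot W^{-1,n}$. When $n=2$, it follows from Wente's inequality $\|da\wedge db\|_{\dot H^{-1}}\ls\|Da\|_2\|Db\|_2$~\cite{Wen,BC}.

Let $w_0$ be the Newtonian potential of $\operatorname{tr}S$. Then
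\[
\Delta(S_{jk}-\p_j\p_kw_0)=\sum_i(\p_iR_{ijk}+\p_jR_{iki}),
\]
so $\|S-D^2w_0\|_{X(\R^n)}=o(1)\ep$ by the Calder\'on--Zygmund and Sobolev inequalities. In particular, $D^2w_0$ has norm $o(1)\ep$ in $X(B_{1/2}\setminus\overline{B_{1/4}})$. Subtracting an affine map and cutting off in this annulus gives $w_\zeta$.

\smallskip\noindent\emph{Step 2: the equation.}
Choose a logarithmic cutoff $0\le\zeta\le1$, equal to $1$ on $B_\theta$ and supported in $\overline{B_{1/4}}$, such that
\[
|D^j\zeta|+|D^j\zeta^p|\ls|x|^{-j}/|\log\theta|\qquad(1\le j\le h).
\]
Since $h<n$, Step 1 applies to $\zeta$ and to $\zeta^p$. We have $\|M_h\|_{p'}\ls\ep^{p-1}$. Proposition~\ref{pr:res} with $w=w_{\zeta^p}$ therefore gives $\int\zeta^pM_h\cdot\xi_h=o(1)\ep^p$. Also $s^n+\sum_{j<h}\int|\xi_j|^{n/j}=o(1)\ep^p$, because $n/j>p$ for $j<h$. By (C),
\begin{equation}\label{fstar}
\int\zeta^p\hat f_*(\mathbf y,A,\xi_h)\le o(1)\ep^p .
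\end{equation}

\smallskip\noindent\emph{Step 3: a G\aa rding inequality.}
For small $c>0$, put $G(\mathbf y,A,\Xi)=\hat f_*(\mathbf y,A,\Xi)-c|\pi(\mathbf y,A)\Xi|^p$. By (C), $\int G(\mathbf y,A,D^{h+1}w)\ge0$ whenever $(\mathbf y,A)$ is constant and $w\in W_0^{h+1,p}$.

Given $\kappa'>0$, choose finitely many smooth functions $\chi_i\ge0$ of $(\mathbf y,A)$, with $\sum_i\chi_i^p=1$ on the fixed compact set. Take their supports so small that $|G(\mathbf y,A,\Xi)-G(\mathbf y_i,A_i,\Xi)|\le\kappa'|\Xi|^p$ on $\supp\chi_i$, for suitable points $(\mathbf y_i,A_i)$. For fixed $\kappa'$, Step 1 applies to $\zeta_i=\zeta\,\chi_i(\mathbf y,A)$. By homogeneity, uniform continuity and~\eqref{hess},
\[
\int\zeta^pG(\mathbf y,A,\xi_h)=\sum_i\int G(\mathbf y,A,\zeta_i\xi_h)\ge\sum_i\int G(\mathbf y_i,A_i,D^{h+1}w_{\zeta_i})-(C\kappa'+o(1))\ep^p .
\]
The last sum is nonnegative and $\kappa'$ is arbitrary. With~\eqref{fstar}, this gives $\|\zeta\xi_h\|_p=o(1)\ep$. By~\eqref{hess} and Lemma~\ref{lm:basic},
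\[
\|D\pi\|_{X(B_\theta)}\ls\|D^{h-1}(\zeta\mathsf B)\|_p+s=o(1)\ep .\qedhere
\]
\end{proof}

\begin{Co}\label{co:graph}
Under the hypotheses of either theorem, $\Phi$ is locally a graph of class $C^{1,\alpha}\cap W^{h+1,p}$ for some $\alpha>0$.
\end{Co}
\begin{proof}
Work in fixed charts near a point $x_0$. The norm $\|D^2\Phi\|_{X(B_s(x))}$ tends to zero with $s$, uniformly for $x$ near $x_0$. Proposition~\ref{pr:decay} thus gives, for all small $s$,
\[
\|D\pi\|_{X(B_{\theta s}(x))}\le\tfrac12\big(\|D\pi\|_{X(B_s(x))}+s^{1/n}\big).
\]
Iteration yields $\|D\pi\|_{L^n(B_s(x))}\le Cs^\alpha$. By Morrey's lemma, $\pi\in C^{0,\alpha}$ near $x_0$.

Choose the ambient chart so that the oriented tangent plane at $x_0$ is $\R^n\times\{0\}$, and let $y$ consist of the first $n$ components of $\Phi$. Near $x_0$, the matrix $Dy$ has bounded inverse. By Lemma~\ref{lm:inv} and scaling, $y$ is bi-Lipschitz near $x_0$. Then $\Phi\circ y^{-1}=(x,u(x))$ with $u\in W^{h+1,p}$, and $Du$ is a smooth function of $\pi$.
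\end{proof}

\subsection{Proof of Theorem~\ref{th:all}}\label{sec:geh}
From now on $\Phi=(x,u)$ is as in Corollary~\ref{co:graph}. We use~\eqref{Mk} and~\eqref{EL} with $s=1$ and variations $(0,w)$. Thus $\rho=1+\sum_{j\le h}|D^{j+1}u|^{1/j}$, and we let $\rho_-$ be the same sum without the term $j=h$. This subsection uses only (G), (C) and the continuity of $Du$, so it also applies to elliptic polynomials.

On a small ball $B=B_{2r}(z)$, put
\[
I=\int_B\rho^n,\qquad \Lambda=r^n\Big(\fint_B\rho^{n-1}\Big)^{\frac n{n-1}}\ls I .
\]
Here $o(1)$ tends to zero with $r$, locally uniformly in $z$. Subtract from $u$ its averaged Taylor polynomial of degree $h$ on $B$, and call the result $v$. The Sobolev--Poincar\'e inequalities give
\begin{equation}\label{SP}
\sum_{j=0}^hr^{j-h-1}\|D^jv\|_{L^p(B)}\ls\Lambda^{1/p},\qquad r^{-1}\|v\|_{L^\infty(B)}+\|Dv\|_{L^\infty(B)}\ls\operatorname{osc}_BDu=o(1).
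\end{equation}
For $j<h$, they also give $\|D^{j+1}u\|_{L^{n/j}(B)}\ls I^{1/p}+r^j\fint_B\rho^j$. Since $n/j>p$, it follows that
\begin{equation}\label{low}
\int_B\rho_-^n\le o(1)I+C\Lambda .
\end{equation}

Test~\eqref{EL} with $w=\eta_{z,r}^pv$. The terms $k=-1,0$ are $o(1)I$ by~\eqref{SP}. For $0<k<h$, we have $\|D^{k+1}w\|_{n/k}\ls I^{1/p}$, so the corresponding term is $\ls I^{1+(h-k)/n}=o(1)I$. Moreover, $\xi_h=\pi(0,D^{h+1}u)+O(\rho_-^h)$. Using (C), \eqref{SP}, \eqref{low} and Young's inequality, we obtain for each $\kappa>0$
\[
\int\hat f_*(\Phi,A,\eta_{z,r}\xi_h)\le(\kappa+o(1))I+C_\kappa\Lambda .
\]
With errors of the same form, we may replace $(\Phi,A)$ by its value at $z$, and $\eta_{z,r}\xi_h$ by $(0,D^{h+1}(\eta_{z,r}v))$. The integral inequality in (C) and~\eqref{low} then give, for each $\kappa>0$ and all small $r$,
\[
\fint_{B_r(z)}\rho^n\le\kappa\fint_{B_{2r}(z)}\rho^n+C_\kappa\Big(\fint_{B_{2r}(z)}\rho^{n-1}\Big)^{\frac n{n-1}}.
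\]
For $\kappa$ small in terms of $n$, this inequality implies $\rho\in L^t_{\loc}$ for some $t>n$, by the Gehring--Giaquinta--Modica lemma~\cite[Ch.~V, Prop.~1.1]{Gia}. Hence $u\in W^{h+1,q}_{\loc}$ for some $q>p$. \qed

\subsection{Proof of Theorem~\ref{th:even}}\label{sec:boot}
By Section~\ref{sec:geh}, $u\in W^{h+1,q}_{\loc}$ for some $q>2$. Equation~\eqref{EL} has the form
\begin{equation}\label{sys}
(D^{h+1})^*\big(a(x,u,Du)D^{h+1}u\big)=\sum_{k=0}^{h+1}(D^k)^*b_k .
\end{equation}
Here $a$ is smooth and satisfies the Legendre--Hadamard condition, and
\[
|b_0|\ls\rho^n,\qquad |b_k|\ls\rho^{n+1-k}\quad(1\le k\le h),\qquad |b_{h+1}|\ls\rho_-^h .
\]
The $b_k$ are smooth functions of the $(h+1)$-jet of $u$, and $b_{h+1}$ depends only on the $h$-jet.

Put $t=\frac12-\frac1q>0$. By the Sobolev embedding, $D^{j+1}u$ has every finite integrability exponent whose inverse is at least $\frac jn-t$. In particular $\rho\in L^{hq}_{\loc}$. For $1\le d\le h$, the term $b_{h+1-d}$ has inverse exponent $\frac{h+d}{hq}<1$, and
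\[
\frac{h+d}{hq}-\frac dn=\frac12-\Big(1+\frac dh\Big)t .
\]
The term $b_0$ is as integrable as $b_1$. The term $b_{h+1}$ is bounded if $h=1$. Otherwise it has every finite exponent whose inverse is at least $\frac12-\frac h{h-1}t$.

Thus the right side of~\eqref{sys} lies in $W^{-h-1,\tilde q}_{\loc}$ for every $\tilde q\in(2,\infty)$ with $\frac12-\frac1{\tilde q}\le(1+\frac1h)t$. The interior $L^{\tilde q}$ theory for such systems with continuous coefficients (see~\cite{DK}) gives $u\in W^{h+1,\tilde q}_{\loc}$. After finitely many steps, $u\in W^{h+1,q}_{\loc}$ for all $q<\infty$.

Now $a$ and $b_{h+1}$ are $C^{0,\alpha}$ for all $\alpha<1$, and the other $b_k$ lie in every $L^q_{\loc}$. Schauder estimates give $u\in C^{h+1,\alpha}$. If $u\in C^{h+l,\alpha}$ with $l\ge1$, then $a,b_{h+1}\in C^{l,\alpha}$ and $b_k\in C^{l-1,\alpha}$, so $u\in C^{h+l+1,\alpha}$. Hence $u$ is smooth. For analytic data, $u$ is a smooth solution of an analytic elliptic system, and is analytic by Morrey's theorem~\cite{Mor}.

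Finally, the components of a bi-Lipschitz harmonic chart are weakly harmonic for $g$ in the graph coordinates. They are therefore smooth, respectively analytic. Being bi-Lipschitz, the chart is a diffeomorphism of the same class. \qed

\subsection{Proof of Corollary~\ref{co:H}}
All three Lagrangians satisfy (G), (C) and (R). In case (iii), the equation has the form~\eqref{sys}, with the same bounds and with $b_{h+1}$ smooth. The argument of Section~\ref{sec:boot} applies up to the conclusion $u\in C^{h+1,\alpha}$.

In cases (i) and (ii), we have $u\in W^{2,q}_{\loc}$ with $q>n$. Write $nH=\pi(0,V)$, where $V=g^{ij}\p_i\p_ju+\Gamma(x,u,Du)$ and $\Gamma$ is smooth. The density is a function of $(x,u,Du,V)$. Let $Z$ be its derivative in $V$, so that $|V|^{n-1}\ls|Z|\ls(1+|V|)^{n-1}$. The equation reads
\begin{equation}\label{Zeq}
\int Z\cdot\p_i(g^{ij}\p_jw)+b_1\cdot Dw+b_0\cdot w=0,\qquad |b_0|+|b_1|\ls(1+|D^2u|)^n .
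\end{equation}
For $\varphi\in C_c^\infty$, solve $\p_i(g^{ij}\p_jw)=\dv\varphi$ on a ball, with zero boundary values. Since $g^{ij}\in W^{1,q}$, we have $w\in W^{2,q}$ and $\|w\|_{W^{1,(q/n)'}}\ls\|\varphi\|_{(q/n)'}$. Testing~\eqref{Zeq} with $w$ times a cutoff gives $Z\in W^{1,q/n}_{\loc}$ by duality.

The Sobolev embedding and the $W^{2,\tilde q}$ estimates for $g^{ij}\p_i\p_ju=V-\Gamma$ now give $u\in W^{2,\tilde q}_{\loc}$, for every finite $\tilde q$ with
\[
\frac1n-\frac1{\tilde q}\le\frac n{n-1}\Big(\frac1n-\frac1q\Big).
\]
Iterating, we reach every finite $q$. Then $Z$ and $V$ are H\"older continuous, so $u\in C^{2,\alpha}$ for some $\alpha>0$. Schauder estimates for~\eqref{Zeq} then give $Z\in C^{1,\alpha}$.

In case (i), $V$ is a $C^{0,1/(n-1)}$ function of $(x,u,Du,Z)$, so $u\in C^{2,1/(n-1)}$. In case (ii), $V$ is a smooth function of these variables. Then $u\in C^{l+2,\alpha}$ implies $Z,V\in C^{l+1,\alpha}$, and hence $u\in C^{l+3,\alpha}$. Analyticity follows from~\cite{Mor}. \qed

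\section{Counterexamples}\label{sec:ex}
\begin{proof}[Proof of Proposition~\ref{pr:ex}\textup{(i)}]
Let $\Phi(x)=\big(x\otimes x-\frac1n|x|^2I\big)/|x|$, with values in the trace-free symmetric matrices. This is the cone over the classical Veronese minimal immersion of $S^{n-1}$ into a sphere. So $H=0$ away from the origin, and $g$ is uniformly positive definite. Since $|D^{h+1}\Phi|\ls|x|^{-h}$ and $hq<n$, we have $\Phi\in\mathcal I_{h-1,q}$.

For $w\in C_c^\infty$, the immersion $\Phi+tw$ satisfies $|(\nabla^\perp)^{h-1}H|\ls|t||x|^{-h}$ on $\supp w$. Its energy is thus $O(|t|^q)$, and $\Phi$ is critical. The tangent plane is homogeneous of degree zero. It is not constant, because the image of $\Phi$ spans a space of dimension $m>n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:ex}\textup{(ii)}]
We start from the function $\omega(z)=e^{i\log\log(1/|z|)}$ of Frehse's example~\cite{Fre}, defined near $0\in\C$. Away from the origin,
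\[
\Delta\omega=-(1+i)|D\omega|^2\omega,\qquad |D\omega|=\frac1{|z|\log(1/|z|)} .
\]
Put $u(z)=2z\int_0^1t\,\omega(tz)\,dt$. Then $u$ is Lipschitz, $|D^2u|\ls|D\omega|\in L^2$, and $\p_zu=\omega$. So $\Phi=(z,u)$ is a weak immersion of a small disc into $\C^2$, and its tangent plane has no limit at $0$.

Choose a smooth function $\ell$ on $[0,\infty)$, constant near $0$, with $\ell(|D\omega(z)|)=\log\log(1/|z|)$ on this disc. Then $t\ell'(t)\to0$ as $t\to\infty$. Choose $b\in C_c^\infty(\C,\R)$ with $|b|\le\frac14$, $b(1)=0$ and $\nabla b(1)=-2-2i$. Define
\[
\Psi(\zeta,t)=t^2-2\int_0^tr^2\ell'(r)\,dr+t^2\,b\big(\zeta e^{-i\ell(t)}\big).
\]
Then $|\Psi|+|\p_\zeta\Psi|+t|\p_t\Psi|\ls t^2$ and $t\,\p_t\Psi\ge t^2-C$.

For graphs over $\C\times\{0\}$, the tangent plane determines $Du$, and $\II$ is a linear isomorphic image of $D^2u$. So $\Psi(\p_zu,|D\p_zu|)/\sqrt{\det g}$ is a smooth function of $(P,\II)$. Glue it to $|\II|^2$, using a cutoff in $P$ that equals $1$ near the closure of the set of tangent planes of $\Phi$. The resulting $f$ satisfies (G). It satisfies (C) because $\int|D\p_zw|^2=\frac14\int|D^2w|^2$ for compactly supported $w$, and because (C) is preserved under convex combinations.

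At $(\zeta,t)=(\omega,|D\omega|)$ we have $\zeta e^{-i\ell(t)}=1$. Hence $\p_t\Psi=2t$ and $\p_\zeta\Psi=-2(1+i)t^2\omega$. Away from the origin, the first variation in a direction $(0,w)$ is therefore $\int(-2\Delta\omega+\p_\zeta\Psi)\cdot\p_zw=0$. Since $\Phi$ is smooth there, tangential variations also contribute nothing. So $\Phi$ is critical on the punctured disc.

The map $\Phi\mapsto-\Phi(-\,\cdot)$ preserves the energy and fixes $\Phi$. So the first variation vanishes on even test fields. If $w$ is odd, then $w(0)=0$. For logarithmic cutoffs $\chi_k$ equal to $1$ near $0$ and with shrinking supports, $D(\chi_kw)\to0$ boundedly a.e.\ and $D^2(\chi_kw)\to0$ in $L^2$. The first variation thus vanishes on odd fields as well.
\end{proof}

\end{document}
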